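\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}[Proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{Note}[Proposition]{Note}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\cG}{\mathcal G}
\newcommand{\ee}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\lap}{\lessapprox}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Stabilization of the hydrogen atom]{Stabilization of the hydrogen atom by strong time periodic fields of arbitrary frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $i\psi_t=(-\Delta-b/|x|-Ex_3\cos\omega t)\psi$, $x\in\RR^3$, as $E\to\infty$ with $\omega>0$ fixed and arbitrary. We prove the stabilization predicted by Gavrila and coworkers: a very strong field makes the atom long lived.

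For a state in the lowest field-dressed level, the probability that the electron has not escaped by time $t$ is $e^{-\gamma t}+o(1)$, uniformly in $t\ge0$. Here $\gamma\sim C\,b^4\omega^2E^{-2}\log E$, and we identify $C$. The electron escapes with $n$ photons with limiting probability $6/(\pi n)^2$. Each excited dressed level obeys a golden rule and lives at least as long, up to a constant factor. The lowest dressed level can be reached from the ground state of the unperturbed atom with probability arbitrarily close to one, uniformly in the final amplitude.

The proof rests on an averaging estimate for the moving Coulomb singularity, valid in all photon channels at once.

\bigskip
\noindent{\bf Keywords:} Ionization rate, stabilization, AC Stark effect, Floquet theory, Coulomb potential.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and overview of results}

For an atom in a periodic electric field one wants to know whether it ionizes, and how fast. For weak fields the rate is given by perturbation theory and grows with the field; for hydrogen, see \cite{Y,GY}. Costin, Lebowitz and Tanveer \cite{CLT} dispensed with the smallness of the forcing. They proved ionization of a Coulomb system, but with a radial, compactly supported forcing in place of the dipole field, and without information on how the lifetime depends on the amplitude. A dipole field of any size was treated in \cite{CLS} for a one-dimensional $\delta$ well. The survey \cite{CLST} of this program points out that in large fields ionization need not be monotone in the field strength.

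The best known prediction of this kind is \emph{adiabatic stabilization}. Using the high frequency expansion of \cite{GK}, Pont and Gavrila \cite{PG} found that the ionization rate of hydrogen eventually decreases as the intensity grows. Gavrila, Simbotin and Stroe \cite{GSS} later argued that at large intensity the frequency need not be high. These conclusions rest on formal iteration and numerics, and have been debated for a long time; see the review \cite{G} and, for a recent experiment, \cite{D}. The rigorous strong field results known to us concern pulses of bounded duration \cite{FKS,FPS}, and they point the other way: a pulse that gives the electron a large kick ionizes the atom almost completely. Averaging theorems such as \cite{EKS} send the frequency to infinity on a bounded time interval, and do not see the decay.

We prove stabilization for the three-dimensional Coulomb potential in a linearly polarized dipole field, at every fixed frequency. We find the exact asymptotics of the lifetime and of the photoelectron spectrum. We also show that the stabilized atom can be prepared from the ordinary ground state, despite the very short lifetimes at intermediate intensities found in \cite{PG}. To our knowledge, stabilization has not been proved before for this equation.

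\subsection{Setting}
Let $b>0$, $H_C=-\Delta-b/|x|$ and $\ee=(0,0,1)$. The wave function solves
\begin{equation}\label{sch}
i\psi_t=\big(H_C-\mathcal E(t)x_3\big)\psi,\qquad x\in\RR^3 .
\end{equation}
If $\ddot q=-2\mathcal E$, the Kramers--Henneberger substitution \cite{He}
\[
\psi(t,x)=\exp\Big(-\tfrac i2\dot q x_3-\tfrac i4\textstyle\int^t\dot q^2\Big)\,u(t,x+q\ee)
\]
turns \eqref{sch} into the equation for an electron and a moving nucleus,
\begin{equation}\label{KH}
iu_t=(-\Delta-b/r)u,\qquad r=|x-q(t)\ee| .
\end{equation}
We denote its propagator by $U(t,t')$; see \S\ref{Areg}. Except in Theorem~\ref{T3},
\[
\mathcal E(t)=E\cos\omega t,\qquad q(t)=\alpha\cos\omega t,\qquad \alpha=2E/\omega^2 .
\]
The parameters $b$ and $\omega$ are fixed, and $\alpha\to\infty$.

\subsection{The averaged Hamiltonian}
Write $\av{\cdot}$ for the average over a period, and set
\[
H_\alpha=-\Delta-b\av{r^{-1}},\qquad x_\pm=\pm\alpha\ee,\qquad d=\min_\pm|x-x_\pm|,\qquad \ell=(\alpha/b^2)^{1/3}.
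\]
The low eigenfunctions of $H_\alpha$ split into two lobes of size $\ell$ at the turning points $x_\pm$. This is the dichotomy discovered in \cite{PWGM}; see also \cite{G}. Each lobe is governed by the parameter-free operator
\[
h=-\Delta-W,\qquad W(y)=\frac1\pi\int_0^\infty\frac{d\sigma}{\sqrt{2\sigma}\,|y+\sigma\ee|}.
\]
The function $W$ is positive and homogeneous of degree $-1/2$, with a logarithmic singularity on a half-line. Thus $h$ has essential spectrum $[0,\infty)$ and infinitely many negative eigenvalues. Its normalized ground state $\varphi$, with eigenvalue $\Lambda_0$, is continuous and strictly positive.

\begin{Lemma}\label{Lspec}
Let $\Lambda<0$ be an eigenvalue of $h$ of multiplicity $\mathfrak m$, at distance more than $3\delta_0$ from the rest of the spectrum. For large $\alpha$, the spectrum of $\ell^2H_\alpha$ in $[\Lambda-2\delta_0,\Lambda+2\delta_0]$ consists of $2\mathfrak m$ eigenvalues, which tend to $\Lambda$. Let $\cG$ be their spectral subspace. Every unit vector $\phi\in\cG$ satisfies
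\begin{equation}\label{env}
|\phi|+\ell|\nabla\phi|\le C\Phi,\qquad \Phi:=\ell^{-3/2}(1+d/\ell)^{-3}.
\end{equation}
If $\Lambda=\Lambda_0$, then $\ell^3\big(|\phi(x_+)|^2+|\phi(x_-)|^2\big)\to\varphi(0)^2$ uniformly in $\phi$, and the distance from $\ell^{-3/2}\varphi((\cdot-x_+)/\ell)$ to $\cG$ tends to zero.
\end{Lemma}
\noindent See \S\ref{Aspec} for the proof. We call $\cG$ a \emph{dressed level}, write $\Pi$ for the orthogonal projection onto it, and put $H=H_\alpha|_{\cG}$. The lowest dressed level is spanned by the two lowest eigenfunctions of $H_\alpha$.

\subsection{Ionization}
An electron in a dressed level swings out to distance $2\alpha$ from the nucleus. We therefore measure survival of the atom by
\[
P(t)=\int_{|x|\le3\alpha}|\psi(t,x)|^2dx=\int_{r\le3\alpha}|u(t,x)|^2dx .
\]

\subsection{Floquet space formulation}
The scaling $(t,x,b,\alpha)\mapsto(\omega t,\sqrt\omega\,x,b/\sqrt\omega,\sqrt\omega\,\alpha)$ reduces the problem to $\omega=1$. We assume $\omega=1$ here and in all proofs.

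Let $\TT=\RR/2\pi\mathbb Z$, with measure $dt/2\pi$. The Floquet operator $K$ on $L^2(\TT\times\RR^3)$ is defined, as in \cite{Ho}, by
\begin{equation}\label{How}
(e^{-i\sigma K}f)(t)=U(t,t-\sigma)f(t-\sigma).
\end{equation}
On $\mathcal D=L^2(\TT;H^2)\cap H^1(\TT;L^2)$ we have $K=K_0-b/r$, where $K_0=-i\partial_t-\Delta$. We expand $f=\sum f_ne^{-int}$ and put $p=-i\nabla$. On the $n$-th mode $K_0$ acts as $p^2-n$. Functions of $x$ alone are identified with the mode $n=0$. The scalar product $(\cdot,\cdot)$ is linear in its second argument.

\section{Main results}

\begin{Theorem}[Stabilization]\label{T1}
Fix $b,\omega>0$ and let
\begin{equation}\label{gamma}
\gamma=\frac{2\pi^2}{9}\,\varphi(0)^2\,\frac{b^4\log\alpha}{\omega^2\alpha^2}
\ \sim\ \frac{\pi^2}{18}\,\varphi(0)^2\,b^4\omega^2\,\frac{\log E}{E^2}.
\end{equation}
Let $u(0)$ be a unit vector in the lowest dressed level. As $E\to\infty$, uniformly in $u(0)$,
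\begin{equation}\label{law}
\sup_{t\ge0}\big|P(t)-e^{-\gamma t}\big|\to0 ,
\end{equation}
and for each integer $n\ge1$,
\begin{equation}\label{ati}
\sup_{t\ge\alpha^2}\Big|\,\big\|\one_{|p^2-n\omega|<\omega/2}\,u(t)\big\|^2-\frac6{\pi^2n^2}\Big|\to0 .
\end{equation}
\end{Theorem}
\noindent The proof, in \S\ref{PT1}, uses Theorem~\ref{T2} below. In \eqref{ati}, $p^2$ is the drift energy of the electron.

\medskip
\noindent{\bf The golden rule for an arbitrary dressed level.} For $\phi\in\cG$ let
\[
a_n(k)=\big\langle e^{in\omega t-ikq(t)}\phi(q(t)\ee)\big\rangle .
\]
Define nonnegative operators on $\cG$ by
\begin{equation}\label{Gn}
(\phi,\Gamma_n\phi)=\frac{4\pi b^2}{n^2\omega^2}\int_{k^2<n\omega}|a_n(k)|^2dk,\qquad \Gamma=\sum_{n\ge1}\Gamma_n .
\end{equation}

\begin{Theorem}\label{T2}
Fix $b,\omega>0$ and a negative eigenvalue of $h$. There are $c,C>0$ such that, for large $\alpha$, there is a self-adjoint operator $\Sigma$ on $\cG$ with the following properties. We have $\|\Gamma\|\le C\alpha^{-2}\log\alpha$ and $\|\Sigma\|\le C\alpha^{-2}(\log\alpha)^C$. With $A=H+\Sigma-\frac i2\Gamma$, every solution of \eqref{KH} with $u(0)=\phi\in\cG$, $\|\phi\|=1$, satisfies
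\[
\big\|\Pi u(t)-e^{-itA}\phi\big\|+\big|P(t)-\|e^{-itA}\phi\|^2\big|\le C\alpha^{-c},\qquad 0\le t\le\alpha^{2+c}.
\]
\end{Theorem}
\noindent This is proved in \S\ref{PT2}. It implies $P(t)\ge\exp(-Ct\alpha^{-2}\log\alpha)-C\alpha^{-c}$ for all $t\ge0$.

\medskip
\noindent{\bf Switching the field on.} Let $t_j=2\pi j/\omega$.

\begin{Theorem}\label{T3}
Fix $b,\omega,\delta>0$. There are an integer $j_0$ and a pulse $\mathcal E_0\in C_c^\infty(-\infty,t_{j_0})$ with the following property. Let the atom be in the ground state of $H_C$ before the pulse. Let $\mathcal E=\mathcal E_0$ for $t<t_{j_0}$, and
\[
\mathcal E(t)=\min(j,j_1)^{4/3}\cos\omega t\qquad\text{for } t_j\le t<t_{j+1},\ j\ge j_0 .
\]
Then, for all sufficiently large $j_1$,
\[
\sup_{t\ge0}\big|P(t_{j_1}+t)-e^{-\gamma t}\big|\le\delta ,
\]
where $P$ and $\gamma$ are formed with the final amplitude $E=j_1^{4/3}$.
\end{Theorem}
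\noindent This is proved in \S\ref{PT3}. The pulse $\mathcal E_0$ is not monochromatic. It does not depend on the final amplitude.

\begin{Note}
(i) Formula \eqref{Gn} is a form of the Born rate of the high frequency theory \cite{GK,PG,G}, and we claim no novelty for the formula itself. The new point is that it governs the true evolution, at a frequency which may lie far below the binding energy $b^2/4$.

(ii) The error in \eqref{law} tends to zero as $E\to\infty$. We do not determine the tail of $P(t)$ at fixed $E$, and we do not construct resonance poles. All statements concern the nonrelativistic dipole equation \eqref{sch}.
\end{Note}

\section{Proofs}

\noindent{\bf Outline of the ideas.} The perturbation $r^{-1}-\av{r^{-1}}$ is singular, and it is no smaller than the potential that binds the electron. Also, the width we seek, about $\alpha^{-2}$, is far below the size $\alpha^{-4/3}$ of the individual second order terms.

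In Step 1 we show that the moving charge is close to a smooth static potential $w$, in a norm that measures the distance to the free energy shell. (Norms of this type go back to Bourgain; for stationary problems see \cite{HT}.) The potential $w$ is not small: an electron moving along the axis picks up from it a phase of order $\log\alpha$. We control it by a flux inequality.

In Step 2 a phase factor removes the nonresonant part of the perturbation. What remains is a source concentrated on the path of the nucleus. The same flux inequality shows that the waves it emits do not come back.

Step 3 is a Schur--Feshbach reduction to $\cG$, a familiar route to exponential decay laws; see for instance \cite{JN}.

\subsection{The space $X$}
Fix a dressed level. Throughout,
\[
z=\lambda+i\eta,\qquad \lambda\in I:=\{\lambda:|\ell^2\lambda-\Lambda|\le\delta_0\},\qquad \alpha^{-3}\le\eta\le\alpha^{-1},
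\]
\[
L=\alpha^{1/400},\qquad \kappa=L^{-1/4},\qquad \epsilon=10^{-4},\qquad \rho=(x_1^2+x_2^2)^{1/2}.
\]
We write $x\lesssim y$ for $x\le Cy$, and $x\lap y$ for $x\le C(\log\alpha)^Cy$. Constants do not depend on $\alpha$, $z$, the unit vector $\phi\in\cG$, or (unless it is said to be fixed) the mode $n$. Define
\[
\|u\|_X=\big\||K_0-z|^{1/2}u\big\|,\qquad \|f\|_{X^*}=\big\||K_0-z|^{-1/2}f\big\| .
\]
The restrictions of these norms to the $n$-th mode are denoted by $X_n$ and $X_n^*$. Note that $\eta\|u\|^2\le\|u\|_X^2$ and $\|v\|_{X_0}^2\asymp\|\nabla v\|^2+\ell^{-2}\|v\|^2$.

Fix a radial Schwartz function $\beta\ge0$ with $\int\beta=1$ and $\hat\beta$ supported in the unit ball. For $s>0$ put $\beta_s=s^{-3}\beta(\cdot/s)$ and
\[
F_s(t,x)=\big(\beta_s*|\cdot|^{-1}\big)(x-q(t)\ee),\qquad G_s=\int_0^t\big(F_s-\av{F_s}\big)\,dt' .
\]
The function $G_s$ is periodic and odd in $t$, so $\av{G_s}=0$. By Newton's theorem, for every $k$,
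\begin{equation}\label{Fs}
F_s\asymp\frac1{r+s},\qquad |\nabla F_s|\lesssim\frac1{(r+s)^2},\qquad 0\le\frac1r-F_s\le\frac{C_k}{r(1+r/s)^k}.
\end{equation}

\subsection{Step 1. Averaging}
Let
\[
w=\av{F_L},\qquad H_1=p^2-bw,\qquad R_1(\zeta)=(H_1-\zeta)^{-1},\qquad R_0(\zeta)=(p^2-\zeta)^{-1}.
\]

\begin{Proposition}\label{Pav}
We have $\|w^{1/2}u\|+\|r^{-1/2}u\|\lap\|u\|_X$, and
\[
\big|(u,(r^{-1}-w)v)\big|\lap L^{-1/2}\|u\|_X\|v\|_X .
\]
\end{Proposition}

\begin{Proposition}\label{Plap}
For $n\ne0$, $\|R_1(n+z)f\|_{X_n}\lap\|f\|_{X_n^*}$.
\end{Proposition}
\noindent See \S\ref{Sav} and \S\ref{Slap} for the proofs.

\subsection{Step 2. The source and the emitted waves}
From now on $s=\alpha^{-1/2}$ and $G=G_s$, unless stated otherwise. Define an isometry $J:\cG\to L^2(\TT\times\RR^3)$, with range in $\mathcal D$, by $J\phi=e^{ibG}\phi$. Let $T=KJ-JH$ and $N=r^{-1}-F_s$. Differentiation gives
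\begin{equation}\label{T}
T\phi=e^{ibG}\Big[-b(N-\av N)\phi-ib(\Delta G)\phi-2ib\nabla G\cdot\nabla\phi+b^2|\nabla G|^2\phi\Big].
\end{equation}
The source associated with $\phi$, and the wave it emits, are
\[
f=\sum_{0<|n|\le\ell}f_ne^{-int},\qquad f_n=-\frac{4\pi b}{n}\big\langle e^{int}\phi(q\ee)\,\beta_s(x-q\ee)\big\rangle ,
\]
\[
v=\sum_{0<|n|\le\ell}v_ne^{-int},\qquad v_n=R_1(n+z)f_n .
\]
With $\hat f(\xi)=\int e^{-i\xi\cdot x}f\,dx$, we have
\begin{equation}\label{fhat}
\hat f_n(\xi)=-4\pi b\,n^{-1}\hat\beta(s\xi)\,a_n(\xi_3).
\end{equation}

\begin{Proposition}\label{Psrc}
The operator $J^*T$ is self-adjoint, and
\begin{gather*}
\|T\phi-f\|_{X^*}\lap\alpha^{-7/6},\qquad \|f_n\|_{X_n^*}\lap(\alpha|n|)^{-1},\qquad \|J^*T\|\lap\alpha^{-2},\\
\|J\phi\|_{X^*}\lap\ell,\qquad \|J\phi-\phi\|_{X^*}\lap\alpha^{-1/4}\ell,\qquad \|J\phi-\phi\|\lesssim\alpha^{-1/4}.
\end{gather*}
\end{Proposition}

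\begin{Lemma}\label{Lwidth}
For all $n\ge1$, $\|\Gamma_n\|\lesssim(\alpha n)^{-2}\log(n\ell)$. For $1\le n\le\ell$,
\begin{gather}
|a_{\pm n}(k)|^2\lesssim\alpha^{-2}(|k|+1/\ell)^{-1},\label{an}\\
(\phi,\Gamma_n\phi)=\frac{4b^2}{\alpha n^2}\big(|\phi(x_+)|^2+|\phi(x_-)|^2\big)\log(\ell\sqrt n)+O\big((\alpha n)^{-2}\big).\label{Gas}
\end{gather}
\end{Lemma}

Choose a smooth partition $g_-^2+g_0^2+g_+^2=1$ by fixed nonnegative functions of $p_1/\kappa$. We take $g_\pm$ supported in $\pm p_1\ge\kappa$ and mirror images of each other, and $g_0$ supported in $|p_1|\le2\kappa$.

\begin{Proposition}[The emitted waves do not return]\label{Pout}
{\rm(i)} For $1\le n\le\ell$,
\[
\|g_0v_n\|_{X_n}^2+\sum_\pm\int_{\pm x_1\le0}(w+\eta)|g_\pm v_n|^2\lap\kappa^{1/2}(\alpha n)^{-2}.
\]
{\rm(ii)} Put $\Gamma_n=0$ for $n<0$. For $0<|n|\le\ell$ there are self-adjoint $\Sigma_n$, independent of $z$, such that
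\[
(f_n,v_n)=\big(\phi,(\Sigma_n+\tfrac i2\Gamma_n)\phi\big)+O(n^{-2}\alpha^{-2-\epsilon}).
\]
\end{Proposition}
\noindent These three statements are proved in \S\S\ref{Ssrc}--\ref{Sout}.

\subsection{Step 3. Reduction to the dressed level}
The matrix $J^*(K-z)^{-1}J$ has positive definite imaginary part, so it has an inverse $M=M(z)$. Put $Y=J-(K-z)^{-1}JM$. Then
\begin{equation}\label{res}
(K-z)^{-1}J=(J-Y)M^{-1},\qquad J^*Y=0 .
\end{equation}

\begin{Proposition}\label{Pred}
There is a self-adjoint $\Sigma$, independent of $z$, with $\|\Sigma\|\lap\alpha^{-2}$, such that $A=H+\Sigma-\frac i2\Gamma$ satisfies
\[
\|M-(A-z)\|\lesssim\alpha^{-2-\epsilon}.
\]
Moreover, $\|v\|_X\lap\alpha^{-1}$ and $\|Y\phi-v\|_X\lesssim\alpha^{-1-\epsilon}$.
\end{Proposition}

\begin{proof}
Let $y=Y\phi$. By \S\ref{Areg}, $y\in\mathcal D$, so $\|y\|_X<\infty$. We have
\[
(K-z)y=T\phi+J\mu,\qquad \mu=(H-z-M)\phi .
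\]
Apply $J^*$, and use $J^*K=HJ^*+T^*$ and $J^*y=0$. This gives
\begin{equation}\label{mu}
\mu=T^*y-J^*T\phi,\qquad M\phi=(H+J^*T-z)\phi-T^*y .
\end{equation}

Let $K_1$ act as $H_1-n$ on the modes $n\ne0$, and as $H_\alpha(1-\Pi)$ on the mode $0$. The spectrum of the last operator is at distance at least $\delta_0\ell^{-2}$ from $z$. By \eqref{form} below, $H_\alpha(1-\Pi)+C\ell^{-2}\asymp p^2+\ell^{-2}$. Together with Proposition~\ref{Plap}, this gives $\|(K_1-z)^{-1}\|_{X^*\to X}\lap1$. In particular $v=(K_1-z)^{-1}f$ satisfies $\|v\|_X\lap\alpha^{-1}$.

Now $K=K_1+D+H\Pi$, where $\Pi$ acts on the mode $0$, and $D$ is $-b(r^{-1}-w)$ with its $(0,0)$ block deleted. Propositions~\ref{Pav} and \ref{Psrc} give
\[
\|Dy\|_{X^*}\lap L^{-1/2}\|y\|_X,\qquad \|J\mu\|_{X^*}\lap\ell\big(\alpha^{-1}\|y\|_X+\alpha^{-2}\big).
\]
For $\phi'\in\cG$ we have $(\phi',y)=(\phi'-J\phi',y)$. Hence
\[
\|H\Pi y\|_{X^*}\lesssim\ell^{-1}\|\Pi y\|\lap\alpha^{-1/4}\|y\|_X .
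\]
Altogether $\|(K_1-z)y-f\|_{X^*}\lap\alpha^{-7/6}+L^{-1/2}\|y\|_X$. Inverting $K_1-z$ and absorbing the last term, we get $\|y-v\|_X\lap L^{-1/2}\alpha^{-1}$.

It follows that $(\phi,T^*y)=(f,v)+O(\alpha^{-2-\epsilon})$. Insert Proposition~\ref{Pout}(ii) in \eqref{mu}, and polarize. Since $\sum_{n>\ell}\|\Gamma_n\|\lap\alpha^{-2}/\ell$, the estimate for $M$ holds with $\Sigma=J^*T-\sum\Sigma_n$. Finally, $|(f,v)|\lap\alpha^{-2}$ gives the bound on $\Sigma$.
\end{proof}

\subsection{Proof of Theorem~\ref{T2}}\label{PT2}
The bound on $\Gamma$ follows from Lemma~\ref{Lwidth}. Take $\eta=\alpha^{-2-\epsilon/2}$.

Since $\Gamma\ge0$, $e^{-i\sigma A}$ is a contraction for $\sigma\ge0$. Thus $\|(A-z)^{-1}\|\le1/\eta$ and, by Plancherel, $\int\|(A-z)^{-1}\|^2d\lambda\lesssim1/\eta$. Also $\|A-H\|\lap\alpha^{-2}$, and $\|(A-z)^{-1}\|\le2\|(H-\lambda)^{-1}\|$ when $\lambda$ is farther than $2\|A-H\|$ from the spectrum of $H$. With Proposition~\ref{Pred} these facts yield
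\begin{equation}\label{L1}
\begin{gathered}
\int_I\|M^{-1}-(A-z)^{-1}\|\,d\lambda\lesssim\alpha^{-\epsilon/2},\qquad \int_I\|M^{-1}\|\,d\lambda\lap\alpha^{\epsilon/2},\\
\int_{\RR\setminus I}\|\Im(A-z)^{-1}\|\,d\lambda\lesssim(\eta+\|\Gamma\|)\ell^2\lesssim\alpha^{-1}.
\end{gathered}
\end{equation}
For $\sigma\ge0$,
\begin{equation}\label{Poi}
e^{-i\sigma K-\eta\sigma}=\frac1\pi\int e^{-i\sigma\lambda}\Im(K-z)^{-1}d\lambda ,
\end{equation}
and the same holds with $A$ in place of $K$. Taking $\sigma=0$ and using \eqref{L1}, we find $\|\int_{\RR\setminus I}J^*\Im(K-z)^{-1}J\,d\lambda\|\lesssim\alpha^{-\epsilon/2}$. Since $\Im(K-z)^{-1}\ge0$, the Cauchy--Schwarz inequality shows that $\RR\setminus I$ contributes $O(\alpha^{-\epsilon/4})$ to \eqref{Poi} on the range of $J$.

Let $B$ be either $\one_{|x|\le2\alpha^{3/2}}$ or $\one_{|p|\ge\alpha}$. Then $\|Bv\|\lap\alpha^{-1/4}$. In the first case this follows from Lemma~\ref{Lfree}(a) below. In the second it holds because $v$ has only modes $|n|\le\ell$. Also $\|Y\phi-v\|\lesssim\eta^{-1/2}\alpha^{-1-\epsilon}$. Hence $\|BY\|\lesssim\alpha^{-3\epsilon/4}$, and by \eqref{res} and \eqref{L1},
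\[
\int_I\big\|B(1-JJ^*)(K-z)^{-1}J\big\|\,d\lambda\lap\alpha^{-\epsilon/4}.
\]
The same holds at $\bar z$, since $u(t,x)\mapsto\overline{u(-t,x)}$ commutes with $K$, $J$ and $B$. We insert these bounds in \eqref{Poi} and use $\|J\phi-\phi\|\lesssim\alpha^{-1/4}$. With $c=\epsilon/5$ we obtain
\begin{equation}\label{Bev}
\big\|B(e^{-i\sigma K}\phi-e^{-i\sigma A}\phi)\big\|\lesssim\alpha^{-c},\qquad 0\le\sigma\le1/\eta .
\end{equation}

It remains to return to $u$. By Hardy's inequality and \eqref{env}, $\|(p^2-b/r)\phi'\|\lesssim1/\ell$ for unit $\phi'\in\cG$, at all times. Therefore
\begin{equation}\label{slow}
\|(U(t,t')-1)\Pi\|\lesssim1/\ell\qquad\text{if } |t-t'|\le2\pi ,
\end{equation}
and by \eqref{How},
\begin{equation}\label{back}
(e^{-i\sigma K}\phi)(\sigma+\tau)=u(\sigma+\tau)+O(1/\ell),\qquad 0\le\tau\le2\pi .
\end{equation}
So there is $t'\in[\sigma,\sigma+2\pi]$ with $\|B(u(t')-e^{-i\sigma A}\phi)\|\lesssim\alpha^{-c}$ for both choices of $B$. By \eqref{env}, $\|\one_{d\ge\alpha}\Pi\|\lesssim1/\alpha$. With \eqref{slow} this gives $\Pi u(\sigma)=e^{-i\sigma A}\phi+O(\alpha^{-c})$.

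Let $\chi$ be a cutoff between $\one_{|x|\le\alpha^{3/2}}$ and $\one_{|x|\le2\alpha^{3/2}}$, with $|\nabla\chi|\lesssim\alpha^{-3/2}$. Up to $O(\alpha^{-c})$, the vector $u(t')$ has momenta at most $\alpha$. By \eqref{kin} and the continuity equation,
\[
\|\chi u(\sigma)\|^2=\|\chi u(t')\|^2+O(\alpha^{-c})=\|e^{-i\sigma A}\phi\|^2+O(\alpha^{-c}).
\]
Since $\|\Pi u(\sigma)\|^2-C/\alpha\le P(\sigma)\le\|\chi u(\sigma)\|^2$, the theorem follows. \qed

\subsection{Proof of Theorem~\ref{T1}}\label{PT1}
For the lowest level, Lemmas~\ref{Lspec} and \ref{Lwidth} give, in norm and for fixed $n$,
\begin{equation}\label{Glim}
\gamma^{-1}\Gamma_n\to\frac6{\pi^2n^2},\qquad \gamma^{-1}\Gamma\to1 .
\end{equation}
Here we used $\ell^{-3}=b^2/\alpha$ and $\log\ell\sim\frac13\log\alpha$. Differentiating the norm, we get $\|e^{-itA}\phi\|^2=e^{-(1+o(1))\gamma t}$ uniformly in $t$. Thus Theorem~\ref{T2} proves \eqref{law} for $t\le\alpha^2$. Since $\gamma\alpha^2\to\infty$, it remains to prove \eqref{ati} and that $\sup_{t\ge\alpha^2}P(t)\to0$.

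Fix $n\ge1$. Take $\zeta\in C_c^\infty(-\frac12,\frac12)$ with $0\le\zeta\le1$ and $\zeta=1$ near $0$. Put $Z_\pm=\zeta(p^2-n)g_\pm$.

\begin{Lemma}\label{Lesc}
Uniformly over normalized solutions of \eqref{KH} and times $t\ge t'$,
\[
\|\one_{\pm x_1\ge4\alpha}Z_\pm u(t)\|^2\ge\|\one_{\pm x_1\ge6\alpha}Z_\pm u(t')\|^2-o(1).
\]
\end{Lemma}
\noindent See \S\ref{Sesc} for the proof.

Let $Q=\sum_\pm Z_\pm\one_{\pm x_1\ge6\alpha}Z_\pm$, so that $0\le Q\le1$. Now take $\eta=\alpha^{-2}\sqrt{\log\alpha}$, which is $o(\gamma)$. By Proposition~\ref{Pout}(ii) and \eqref{Glim},
\[
\eta\|v_n\|^2=\Im(f_n,v_n)=\big(3/(\pi n)^2+o(1)\big)\gamma .
\]
Replacing $\|v_n\|^2$ by $(v_n,Qv_n)$ changes the left side by $o(\gamma)$. Indeed, $\|(1-\zeta(p^2-n))v_n\|\lesssim\|v_n\|_{X_n}$, so $\zeta$ may be dropped. Proposition~\ref{Pout}(i) disposes of $g_0v_n$, and of $g_\pm v_n$ on $\pm x_1\le0$. On $|x_1|\le6\alpha$, Lemma~\ref{Lfree}(d) bounds $\eta\int|g_\pm v_n|^2$ by $\eta\alpha^{-1}\kappa^{-1}$ times logarithms.

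By Proposition~\ref{Pred}, the $n$-th mode of $(Y-J)\phi$ is $v_n+O(1)$ in $L^2$. Consequently, uniformly in $\phi'\in\cG$ and $\lambda\in I$,
\[
\eta\|Q^{1/2}(J-Y)\phi'\|^2\ge\big(3/(\pi n)^2-o(1)\big)\gamma\,\|\phi'\|^2 .
\]
Proposition~\ref{Pred} and Plancherel also give
\[
\int_I\|M^{-1}\phi\|^2d\lambda\sim2\pi\int_0^\infty e^{-2\eta\sigma}\|e^{-i\sigma A}\phi\|^2d\sigma\sim2\pi/\gamma .
\]
Taking $\phi'=M^{-1}\phi$ and using \eqref{res}, we conclude that
\[
2\eta\int_0^\infty e^{-2\eta\sigma}\|Q^{1/2}e^{-i\sigma K}J\phi\|^2d\sigma
=\frac\eta\pi\int\|Q^{1/2}(K-z)^{-1}J\phi\|^2d\lambda\ge\frac6{\pi^2n^2}-o(1).
\]
Since $\eta\alpha^2\to\infty$, the range $\sigma\ge\alpha^2/2$ contributes $o(1)$. By \eqref{back}, there is a time $t'\le\alpha^2$ with $(u(t'),Qu(t'))\ge6/(\pi n)^2-o(1)$.

Apply Lemma~\ref{Lesc}, and note that $\|\one_{|x_1|\ge4\alpha}Z_\pm\one_{|x_1|\le3\alpha}\|\to0$. With $u^{\rm out}=\one_{|x_1|>3\alpha}u(t)$, we obtain, uniformly in $t\ge\alpha^2$,
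\[
\|\zeta(p^2-n)u^{\rm out}\|^2\ge\frac6{\pi^2n^2}-o(1).
\]
This holds for every fixed $n$. The cutoffs have disjoint supports, and $\sum6/(\pi n)^2=1$. Hence $\|u^{\rm out}\|\to1$, and each inequality is an asymptotic equality. This gives $P(t)\to0$ and \eqref{ati}. \qed

\subsection{Proof of Theorem~\ref{T3}}\label{PT3}
We will choose the pulse so that $q$ vanishes before it and just after it. Then $q=\alpha_j(\cos t-1)$ on $[t_j,t_{j+1}]$ for $j_0\le j\le j_1$, where $\alpha_j=\alpha(t_j)$ and $\alpha(t)$ is a constant multiple of $t^{4/3}$. One turning point thus stays at the origin. We keep the electron in the lobe at that point. Put $\ell(t)=(\alpha(t)/b^2)^{1/3}$ and $\varphi_t=\ell^{-3/2}\varphi(x/\ell)$. This is the ground state of $h_t=-\Delta-b\,\alpha(t)^{-1/2}W$.

\emph{The ramp.} A direct computation (the lens transform) gives
\[
(i\partial_t-h_t)\Psi=-\frac{\ddot\ell}{4\ell}|x|^2\Psi,\qquad
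\Psi=\exp\Big(\frac{i\dot\ell|x|^2}{4\ell}-i\Lambda_0\int^t\ell^{-2}\Big)\varphi_t .
\]
The right side of the first equation has norm $\lesssim\ell|\ddot\ell|\lesssim t^{-10/9}$. Since $\ell\dot\ell\lesssim t^{-1/9}$, the function $\Psi$ obeys \eqref{env}.

On the $j$-th period let $G$ and $N$ be formed with $s=1$ and the present $q$. Since $G$ vanishes at the ends of each period, $e^{ibG}\Psi$ is continuous in $t$. It solves \eqref{KH} up to the error above, the terms in \eqref{T} with $\Psi$ in place of $\phi$, and a term of modulus $b\,|\av{r^{-1}}-\alpha(t)^{-1/2}W|\,\varphi_t$. We estimate these in $L^1([t_j,t_{j+1}];L^2)$.

By \eqref{Phi}, the terms with $N$ are $\lesssim\av{\Phi(q\ee)}\lesssim\alpha_j^{-5/6}$. By \eqref{Gb} and \eqref{key}, the terms with derivatives of $G$ are $\lap\alpha_j^{-1}$. The functions $\av{r^{-1}}$ and $\alpha_j^{-1/2}W$ are the potentials of charges placed at $-\sigma\ee$, $\sigma>0$, with densities
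\[
\frac{\one_{\sigma<2\alpha_j}}{\pi\sqrt{\sigma(2\alpha_j-\sigma)}}\qquad\text{and}\qquad\frac1{\pi\sqrt{2\alpha_j\sigma}} .
\]
As $\||x+\sigma\ee|^{-1}\varphi_t\|\lesssim1/\sigma$, their difference contributes $O(1/\alpha_j)$. Replacing $\alpha_j$ by $\alpha(t)$ costs $O(\ell^{-2}/j)$.

The total is $O(j^{-10/9})$, which is summable. By Duhamel's formula, $U(t_{j_1},t_{j_0})\varphi_{t_{j_0}}$ equals $\varphi_{t_{j_1}}$ up to a phase and an error $O(j_0^{-1/9})$, uniformly in $j_1$.

\emph{The pulse.} Let $\mathcal S$ be the strong closure of the set of propagators $U(\tau,0)$ of \eqref{KH} with $\tau>0$ and $q\in C_c^\infty(0,\tau)$. It is closed under products. For a compactly supported probability measure $\nu$ on the axis, let $H^\nu=-\Delta-b\,\nu*|x|^{-1}$, with domain $H^2$.

By Hardy's inequality, $\|(U(t,t')-1)f\|\lesssim|t-t'|\,\|f\|_{H^2}$ for every $q$. So the nucleus can be displaced quickly with negligible effect, and $\mathcal S$ contains $e^{-i\tau H^\nu}$, $\tau\ge0$, whenever $\nu$ is a point mass. Trotter's formula \cite[Theorem VIII.30]{RS} extends this to finitely supported $\nu$. Strong resolvent convergence then extends it to all $\nu$.

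Take for $\nu$ the second density above, with $j=j_0$, restricted to $\sigma<\pi^2\alpha_{j_0}/2$. It has mass one. The operators $(1-\theta)H_C+\theta H^\nu$, $0\le\theta\le1$, all belong to the family just described, and each has a simple isolated ground state. By the adiabatic theorem \cite{ASY}, a slow passage along this path carries the ground state of $H_C$ arbitrarily close to that of $H^\nu$, up to a phase. Its propagator is a strong limit of products of exponentials \cite[Theorem X.70]{RS}, so it lies in $\mathcal S$.

Finally, $H^\nu\ge h_{t_{j_0}}$, and their expectations in $\varphi_{t_{j_0}}$ differ by $O(1/\alpha_{j_0})$. The spectral gap of $h_{t_{j_0}}$ is of order $\alpha_{j_0}^{-2/3}$. So the ground state of $H^\nu$ is $\varphi_{t_{j_0}}+O(\alpha_{j_0}^{-1/6})$.

Choose first $j_0$, then the pulse $\mathcal E_0=-\ddot q/2$, then $j_1$ large. By Lemma~\ref{Lspec}, $u(t_{j_1})$ is within $\delta/4$ of a unit vector of the lowest dressed level, translated by $-\alpha_{j_1}\ee$. Theorem~\ref{T1} completes the proof. \qed

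\section{Proofs of intermediate steps}

\subsection{Time averages}
The position $q(t)$ is distributed with density $\pi^{-1}(\alpha^2-y^2)^{-1/2}$. Considering $\sigma\le d/2$ and $\sigma>d/2$ separately, we see that $r\le\sigma$ during a fraction $\lesssim\sigma(\alpha(d+\sigma))^{-1/2}$ of the period. Also $\rho\le r$ and $\rho\le d$. Put $m=(\alpha(d+s))^{-1/2}$. Integration in $\sigma$ gives, for any $s\ge0$ and $k\ge2$,
\begin{equation}\label{avg}
\Big\langle\frac1{r+s}\Big\rangle\lesssim m\log\frac{2(d+s)}{\rho+s}\lesssim\frac1{\sqrt{\alpha(\rho+s)}},\qquad
\Big\langle\frac1{(r+s)^k}\Big\rangle\lesssim\frac m{(\rho+s)^{k-1}} .
\end{equation}
By \eqref{Fs} and $-\Delta F_s=4\pi\beta_s(x-q\ee)$, it follows that
\begin{equation}\label{Gb}
|G_s|\lesssim(\alpha s)^{-1/2},\qquad |\nabla G_s|\lesssim\frac m{\rho+s},\qquad |\Delta G_s|\lesssim\frac m{(\rho+s)^2}.
\end{equation}
The function $\rho^{-1/2}$ is infinitesimally form bounded by $p^2$. Hence \eqref{avg} and scaling give, for every $\delta>0$,
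\begin{equation}\label{form}
w\le\av{r^{-1}}\le\delta p^2+C_\delta\ell^{-2}.
\end{equation}
The envelope $\Phi$ satisfies
\begin{equation}\label{Phi}
\Phi(y)\le(1+|x-y|)^3\Phi(x),\qquad \av{\Phi(q\ee)^k}\lesssim\alpha^{-k/2-1/3}\quad(k=1,2).
\end{equation}
For $\alpha^{-1/2}\le s\le1$,
\begin{equation}\label{key}
\Big\|\frac{(1+d/\ell)\,m\,\Phi}{\rho+s}\Big\|^2\lesssim\alpha^{-2}\int\frac{(1+d/\ell)^{-4}\,dx}{(d+s)(\rho+s)^2}\lap\alpha^{-2}.
\end{equation}

From \eqref{Fs} we also get
\begin{equation}\label{wb}
w\lesssim1/L,\qquad |\nabla w|\lesssim w/L,\qquad w(x)\lesssim(1+|x-y|/L)\,w(y).
\end{equation}
If $g(p)$ is convolution with $\check g$, then \eqref{wb} and Schur's test give
\begin{equation}\label{comm}
\big\|w^{-1/2}[w,g(p)]w^{-1/2}\big\|\lesssim L^{-1}\int(1+|x|/L)\,|x\check g(x)|\,dx .
\end{equation}
For functions of $p_1$ alone the integral is one-dimensional. For $g_0$ and $g_\pm$ the right side is $O((\kappa L)^{-1})$.

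\subsection{Free estimates}
For $\mu\in\RR$ and $v$ defined on $\RR$, $\RR^2$ or $\RR^3$, let $\|v\|_\mu=\||p^2-\mu-i\eta|^{1/2}v\|$.

\begin{Lemma}\label{Lfree}
The following hold uniformly in $\mu$.
\begin{itemize}
\item[(a)] On $\RR^3$, if $|\mu|\ge\frac12$, then for any $x_0$,
\[
\int(1+|x-x_0|)^{-1}|v|^2\lap|\mu|^{-1/2}\log^2(2+|\mu|)\,\|v\|_\mu^2 .
\]
\item[(b)] On $\RR^2$, if $S\ge1$, then $\int_{\rho<S}\rho^{-3/2}|v|^2\lap S^{1/2}(1+|\mu|)^{-1/5}\|v\|_\mu^2$.
\item[(c)] On $\RR^2$, $\int(\rho+s)^{-2}|v|^2\lap\|v\|_\mu^2$.
\item[(d)] On $\RR$, if $\hat v$ is supported in $|\xi|\ge\kappa$, then $\|v\|_\infty^2\lap\kappa^{-1}\|v\|_\mu^2$.
\end{itemize}
\end{Lemma}
\noindent By Fourier transformation in the remaining variables, these give estimates in $X$.

\begin{proof}
Let $\chi$ be the characteristic function of a ball of radius $\sigma$. The trace estimate of \cite{AH} says that $\|\chi\,\delta(p^2-\tau)\chi\|\lesssim\sigma\tau^{-1/2}$. By the spectral theorem,
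\[
\|\chi v\|^2\lesssim\|v\|_\mu^2\int_0^\infty\frac{\sigma\tau^{-1/2}}{|\tau-\mu-i\eta|}\,d\tau .
\]
On $\RR^2$ the operator $\chi\,\delta(p^2-\tau)\chi$ has trace $\sigma^2/4$, so the numerator can be replaced by $\min(\sigma^2,\sigma\tau^{-1/2})$.

For (a), the integral is $\lesssim\sigma|\mu|^{-1/2}\log(|\mu|/\eta)$. Sum over dyadic $\sigma\in[1,|\mu|/\eta]$, and use $\eta\|v\|^2\le\|v\|_\mu^2$ outside the largest ball.

For (b), the dyadic sum of $\sigma^{-3/2}\min(\sigma^2,\sigma\tau^{-1/2})$ over $\sigma\le2S$ is $\lesssim S^{1/2}(1+\tau)^{-1/4}$. Now integrate in $\tau$.

For (c), each dyadic $\sigma\in[s,\eta^{-1/2}]$ contributes at most a multiple of
\[
\int_0^\infty\frac{\min(1,(s^2\tau)^{-1/2})}{|\tau-\mu-i\eta|}\,d\tau\lap1 ,
\]
and the exterior is treated as in (a).

Part (d) follows from Cauchy--Schwarz and $\int_{|\xi|\ge\kappa}|\xi^2-\mu-i\eta|^{-1}d\xi\lap\kappa^{-1}$.
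\end{proof}

\subsection{Proof of Proposition~\ref{Pav}}\label{Sav}
The function $w$ is dominated by an average of the weights in Lemma~\ref{Lfree}(a). Using \eqref{form} for $n=0$, we get for all $n$
\begin{equation}\label{wX}
\|w^{1/2}v\|^2\lap(1+|n|)^{-1/2}\log^2(2+|n|)\,\|v\|_{X_n}^2 .
\end{equation}
In particular $\|w^{1/2}u\|\lap\|u\|_X$. The bound on $\|r^{-1/2}u\|$ will follow from this and the bilinear estimate, which we now prove in two parts.

\smallskip\noindent{\bf(1)} \emph{The smooth part $F_L-w$.} Split $u=u'+u''$, where $u'$ is the part of $u$ with $|p^2-n|\le\frac12$ and $n\le\alpha^4$. Split $v$ in the same way. Where $|p^2-n|>\frac12$ we use $F_L+w\lesssim1/L$. Where $n>\alpha^4$ we use $F_L+w\lesssim\alpha/(1+|x|)$ and Lemma~\ref{Lfree}(a). This gives
\begin{equation}\label{upp}
\|(F_L+w)^{1/2}u''\|\lap L^{-1/2}\|u\|_X .
\end{equation}

Between $u'$ and $v'$ we use
\[
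F_L-w=\partial_tG_L=i[K_0-\lambda,G_L]+i[\Delta,G_L],\qquad |G_L|\lesssim w,\quad |\nabla G_L|\lesssim w/L .
\]
We have $\|(K_0-\lambda)u'\|\le\|u\|_X$ and $\|G_Lv'\|\lesssim L^{-1/2}\|w^{1/2}v'\|$. So the first commutator contributes $\lap L^{-1/2}\|u\|_X\|v\|_X$.

For the second, cut $u'$ and $v'$ into $O(\log\alpha)$ pieces $u^j$, $v^j$ on which $2^j\le1+|p|<2^{j+1}$. The spatial frequencies of $G_L$ are at most $1/L$, so only pieces with $|j-j'|\le1$ interact. By \eqref{wX},
\[
\|w^{1/2}u^j\|\lap2^{-j/2}\|u\|_X,\qquad \|w^{1/2}\nabla u^j\|\lap2^{j/2}\|u\|_X .
\]
Therefore, for such $j$ and $j'$,
\[
|(u^j,[\Delta,G_L]v^{j'})|\le\int|\nabla G_L|\big(|\nabla u^j||v^{j'}|+|u^j||\nabla v^{j'}|\big)\lap L^{-1}\|u\|_X\|v\|_X .
\]

Taking $v=u$ in these bounds, we find $\|F_L^{1/2}u'\|\lap\|u\|_X$. The terms containing $u''$ or $v''$ are then bounded by \eqref{upp} and Cauchy--Schwarz. Thus
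\[
|(u,(F_L-w)v)|\lap L^{-1/2}\|u\|_X\|v\|_X,\qquad \|F_L^{1/2}u\|\lap\|u\|_X .
\]

\smallskip\noindent{\bf(2)} \emph{The singular part.} Let $S=L^2$. By \eqref{Fs},
\[
0\le r^{-1}-F_L\lesssim r^{-1}\one_{r<S}+F_L/L .
\]
It therefore suffices to show that $\int_{r<S}r^{-1}|u|^2\lap L^{-1/2}\|u\|_X^2$. Here we use the acceleration of the nucleus.

Let $\chi$ be a smooth function on $\RR$, with $\one_{|y|<S}\le\chi\le\one_{|y|<2S}$ and with derivatives bounded independently of $\alpha$. On $L^2(\RR)$, the operator
\[
\int_0^{2\pi}e^{itp_3^2}\chi(x_3-q(t))e^{-itp_3^2}dt
\]
has Weyl symbol $\int_0^{2\pi}\chi(x_3+2t\xi-\alpha\cos t)\,dt$. Divide $[0,2\pi]$ into finitely many fixed intervals, on each of which the second or the third $t$-derivative of the argument of $\chi$ has modulus at least $\alpha/2$. The sublevel set lemma \cite{CCW} states that $|g^{(k)}|\ge a$ on an interval implies $|\{|g|\le S\}|\le C_k(S/a)^{1/k}$ there. So the symbol and each of its derivatives are $O((S/\alpha)^{1/3})$. By the Calder\'on--Vaillancourt theorem \cite[Theorem 4.23]{Z}, the norm of the operator has the same bound.

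Put $K_3=-i\partial_t+p_3^2$. Duhamel's formula now gives, on $L^2(\TT\times\RR)$,
\[
\|\one_{|x_3-q|<S}\,y\|^2\lesssim(S/\alpha)^{1/3}\big(\|y\|^2+\|K_3y\|^2\big).
\]
We apply this, for each $(x_1,x_2)$ with $\rho<S$, to the part of $u$ with $|K_3|\le\alpha^{1/7}$, and then use Lemma~\ref{Lfree}(b). To the rest of $u$ we apply Lemma~\ref{Lfree}(b) directly, with $\mu=\lambda-K_3$. The result is
\[
\|\one_{r<S}u\|^2\lap S^2\big((S/\alpha)^{1/3}\alpha^{2/7}+\alpha^{-1/35}\big)\|u\|_X^2\lap S^3\alpha^{-1/35}\|u\|_X^2 .
\]
By H\"older's inequality and Lemma~\ref{Lfree}(b),
\[
\int_{r<S}\frac{|u|^2}r\le\Big(\int_{\rho<S}\frac{|u|^2}{\rho^{3/2}}\Big)^{2/3}\Big(\int_{r<S}|u|^2\Big)^{1/3}\lap L^{8/3}\alpha^{-1/105}\|u\|_X^2 .
\]
Since $L=\alpha^{1/400}$, we have $L^{8/3}\alpha^{-1/105}\le L^{-1/2}$. \qed

\subsection{A flux inequality; proof of Proposition~\ref{Plap}}\label{Slap}
Fix a function $\theta$ with $\hat\theta\in C_c^\infty(-\frac12,\frac12)$ even and nonnegative, and with $\int\theta^2=1$. Then $\theta$ is real and even, and $\theta>0$ on $[-1,1]$. For $y\in\RR$ put
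\[
\theta_y(x)=\theta(\kappa(x_1-y)),\qquad \Theta_y(x)=\int_{\kappa(x_1-y)}^\infty\theta^2 .
\]
Suppose $\hat v$ is supported in $\xi_1\ge\kappa$. Then $\theta_yv$ has frequencies $\xi_1\ge\kappa/2$, so
\begin{equation}\label{pos}
\Re(\theta_y^2v,p_1v)=(\theta_yv,p_1\theta_yv)\ge\tfrac\kappa2\|\theta_yv\|^2 .
\end{equation}
Suppose also that $v\in H^2$ and $(H_1-n-z)v=F$. Pair this equation with $\Theta_yv$ and take imaginary parts. The real potential drops out, and \eqref{pos} gives
\[
\tfrac12\kappa^2\|\theta_yv\|^2+\eta\|\Theta_y^{1/2}v\|^2\le|(\Theta_yv,F)| .
\]
Now $w$ is dominated by an average of functions $(1+|x_1-y|)^{-1}$, and each of these is at most $\eta$ outside an interval of length $2/\eta$. Summing over unit slabs, we obtain for $y_0\le\infty$
\begin{equation}\label{flux}
\int_{x_1\le y_0}(w+\eta)|v|^2\lap\kappa^{-2}\sup_{y\le y_0}|(\Theta_yv,F)| .
\end{equation}
The same proof applies with any $\pm x_j$ in place of $x_1$, and with $\frac12$ in place of $\kappa$.

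We turn to Proposition~\ref{Plap}. Since $R_1=R_0+bR_0wR_0+b^2R_0wR_1wR_0$, it is enough, by \eqref{wX}, to show that $\|w^{1/2}R_1(n+z)w^{1/2}\|\lap1$. For $n<0$ this is clear from $w\lesssim1/L$.

Let $n\ge1$ and $v=R_1(n+z)f$. Choose $\chi_1,\dots,\chi_6\in C_c^\infty(\RR^3)$, each supported in a half-space $\pm\xi_k\ge\frac12$, with sum $1$ near the unit sphere. Evaluate them at $p/\sqrt n$. Then
\[
(H_1-n-z)\chi_jv=\chi_jf-b[w,\chi_j]v .
\]
Use \eqref{flux} with $\frac12$ in place of $\kappa$ and $y_0=\infty$, together with \eqref{wb} and \eqref{comm}. This gives
\[
\|w^{1/2}\chi_jv\|\lap\|w^{-1/2}f\|+L^{-1}\|w^{1/2}v\| .
\]
The remainder $(1-\sum\chi_j)v$ has $L^2$ norm $\lesssim\|f+bwv\|$, so it obeys the same bound. We sum these bounds and absorb the last term. \qed

\subsection{Proof of Proposition~\ref{Psrc}}\label{Ssrc}
By duality, Lemma~\ref{Lfree}(c) and Proposition~\ref{Pav} give
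\begin{equation}\label{dual}
\|F\|_{X^*}\lap\|(\rho+s)F\|,\qquad \|F\|_{X^*}\lap\|r^{1/2}F\| .
\end{equation}
Since $s=\alpha^{-1/2}$, we have $|G|+m\lesssim\alpha^{-1/4}$. The three bounds involving $J\phi$ follow from this, \eqref{dual} and $\|(\rho+s)\phi\|\lesssim\ell$. All terms in the bracket of \eqref{T} but the last have zero time average. So $J^*T=b^2\Pi\av{|\nabla G|^2}\Pi$, whose norm is $\lap\alpha^{-2}$ by \eqref{Gb} and \eqref{key}.

We now go through the terms of \eqref{T}. By \eqref{Fs} and \eqref{Phi},
\[
\|r^{1/2}N\phi\|^2+\|(r+s)N\phi\|^2\lesssim s^2\av{\Phi(q\ee)^2}\lesssim\alpha^{-7/3}.
\]
As $\|(\rho+s)\av N\phi\|\le\|(r+s)N\phi\|$, the terms with $N$ have $X^*$ norm $\lap\alpha^{-7/6}$.

By \eqref{Gb}, \eqref{key} and \eqref{dual}, the functions $e^{ibG}|\nabla G|^2\phi$, $(e^{ibG}-1)(\Delta G)\phi$ and $(e^{ibG}-1)\nabla G\cdot\nabla\phi$ have $X^*$ norm $\lap\alpha^{-5/4}$.

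The function $\nabla G\cdot\nabla\phi$ has no zero mode. So Lemma~\ref{Lfree}(a) and \eqref{key} give
\[
\|\nabla G\cdot\nabla\phi\|_{X^*}\lap\|(1+d)^{1/2}\nabla G\cdot\nabla\phi\|\lap\ell^{-1/2}\alpha^{-1}\lesssim\alpha^{-7/6}.
\]

There remains $-ib(\Delta G)\phi$. For $n\ne0$ its $n$-th mode is $f_n$ with $\phi(q\ee)$ replaced by $\phi(x)$. By \eqref{env} and \eqref{Phi}, $|\phi(x)-\phi(q\ee)|\lesssim\ell^{-1}(1+r)^4\Phi(x)$. Also $(1+r)^4\beta_s(x-q\ee)\le C_ks^{k-3}(r+s)^{-k}$ for each $k\ge3$. Hence, by \eqref{avg},
\begin{equation}\label{fn}
|f_n|\le C_k|n|^{-1}\,m\,\Phi\,s^{k-3}(\rho+s)^{1-k},
\end{equation}
and the replacement changes $f_n$ by at most $\ell^{-1}$ times this bound. Take $k=3$, and use \eqref{dual} and \eqref{key}. We get $\|f_n\|_{X_n^*}\lap(\alpha|n|)^{-1}$. The replacement costs $\lap(\alpha\ell)^{-1}$ in $X^*$, and the modes $|n|>\ell$ cost $\lap\alpha^{-1}\ell^{-1/2}$. \qed

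\subsection{Proof of Lemma~\ref{Lwidth}}
Let $\mathsf T_n$ be the Chebyshev polynomial. Then
\[
a_{\pm n}(k)=\int_{-\alpha}^\alpha e^{-iky}\,\frac{\phi(y\ee)\,\mathsf T_n(y/\alpha)}{\pi\sqrt{\alpha^2-y^2}}\,dy .
\]
On $\alpha-|y|\ge1/n$, the integrand has squared $L^2$ norm $\lesssim\alpha^{-2}\log(n\ell)$. On the rest it has $L^1$ norm $\lesssim\alpha^{-1}n^{-1/2}$. Plancherel's theorem gives the bound on $\|\Gamma_n\|$.

Let $n\le\ell$, and separate the two ends by a fixed partition of unity in $y/\alpha$. The end $y=\alpha$ contributes $e^{-ik\alpha}\int_0^\infty e^{ik\sigma}\sigma^{-1/2}\mathfrak a(\sigma)\,d\sigma$, where
\[
\mathfrak a(0)=\frac{\phi(x_+)}{\pi\sqrt{2\alpha}},\qquad |\mathfrak a|+\ell|\mathfrak a'|\lesssim\alpha^{-1}(1+\sigma/\ell)^{-3}.
\]
Here we used $|\mathsf T_n'|\le n^2\lesssim\alpha/\ell$. The other end is similar. In particular $|a_n|\lesssim\alpha^{-1}\ell^{1/2}$.

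We integrate by parts, using $|\int_\sigma^\infty e^{ik\tau}\tau^{-1/2}d\tau|\le2|k|^{-1}\sigma^{-1/2}$. This gives
\[
a_n(k)=\frac1{\sqrt{2\pi\alpha|k|}}\sum_\pm(\pm1)^ne^{\mp i(k\alpha-\frac\pi4\operatorname{sgn}k)}\phi(x_\pm)+O\Big(\frac1{\alpha\ell^{1/2}|k|}\Big),
\]
and \eqref{an} follows. Now integrate $|a_n|^2$ over $1/\ell<|k|<\sqrt n$. The two diagonal terms give
\[
(\pi\alpha)^{-1}\big(|\phi(x_+)|^2+|\phi(x_-)|^2\big)\log(\ell\sqrt n).
\]
The cross term oscillates like $e^{2ik\alpha}/|k|$ and contributes $O(\alpha^{-2})$. So do the error term and the range $|k|\le1/\ell$. This proves \eqref{Gas}. \qed

\subsection{Proof of Proposition~\ref{Pout}}\label{Sout}
Put $\mathcal N=(\alpha|n|)^{-1}$. By Propositions~\ref{Plap} and \ref{Psrc}, $\|v_n\|_{X_n}\lap\mathcal N$. The multipliers $g_j$, $j\in\{0,+,-\}$, do not increase this norm, and
\begin{equation}\label{geq}
(H_1-n-z)g_jv_n=g_jf_n-b[w,g_j]v_n,\qquad \|w^{-1/2}[w,g_j]v_n\|\lap\frac{\mathcal N}{\kappa L}=\kappa^3\mathcal N .
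\end{equation}

\smallskip\noindent{\bf(i)} We use \eqref{fhat} and polar coordinates in $(\xi_1,\xi_2)$:
\[
\|g_0f_n\|_{X_n^*}^2\lesssim\frac1{n^2}\int_{|k|\le1/s}|a_n(k)|^2\int_0^{s^{-2}}\frac{\min(1,\kappa\tau^{-1/2})}{|\tau+k^2-n-z|}\,d\tau\,dk .
\]
The inner integral is always $\lap1$. If $|k^2-n|\ge\kappa^{1/2}$ it is $\lap\kappa^{1/2}$, as one sees by splitting at $\tau=\kappa$. By \eqref{an}, $\|g_0f_n\|^2_{X_n^*}\lap\kappa^{1/2}\mathcal N^2$. The bound on $g_0v_n$ follows from \eqref{geq}, \eqref{wX} and Proposition~\ref{Plap}.

Next apply \eqref{flux} to $g_+v_n$, with $y_0=-\kappa^{-2}$. By \eqref{fn}, the norm of $f_n$ is polynomially bounded in $\alpha$, and its norm on $|x_1|>1$ is smaller than any power of $1/\alpha$. The kernel of $g_+$ and the tail of $\Theta_y$ decay rapidly on the scale $1/\kappa$. So $\|\Theta_yg_+f_n\|$ is smaller than any power of $1/\alpha$, uniformly for $y\le y_0$. With \eqref{geq} we get
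\[
\int_{x_1\le y_0}(w+\eta)|g_+v_n|^2\lap\kappa\mathcal N^2 .
\]
On the slab $y_0\le x_1\le0$, Lemma~\ref{Lfree}(d) and $w+\eta\lesssim1/L$ give the bound $L^{-1}\kappa^{-3}\mathcal N^2=\kappa\mathcal N^2$. The case of $g_-$ is symmetric.

\smallskip\noindent{\bf(ii)} Let $v'=R_0(n+\bar z)f_n$. The resolvent identity gives
\[
(f_n,v_n)-(f_n,R_0(n+z)f_n)=b\,(v',wv_n).
\]
For $n<0$ this is $\lap\mathcal N^2/L$.

Let $n\ge1$. The proof of (i) applies equally with $R_0$ in place of $R_1$. Moreover $\overline{f_n}$ is the source associated with $\bar\phi\in\cG$, and complex conjugation exchanges $g_+$ and $g_-$. So $v'$ satisfies (i) with the half-spaces reversed. By \eqref{geq}, up to an error $\lap\kappa^3\mathcal N^2$,
\[
(v',wv_n)=\sum_j(g_jv',w\,g_jv_n).
\]
In each term, and on each half-space, one of the two factors is small by (i). Hence $|(v',wv_n)|\lap\kappa^{1/4}\mathcal N^2$, and $\kappa^{1/4}=\alpha^{-1/6400}$.

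It remains to compute the free term. Write $\hat\beta(\xi)^2=\mathfrak b(|\xi|^2)$, so that $\mathfrak b$ is smooth, $\mathfrak b(0)=1$, and $\mathfrak b=0$ on $[1,\infty)$. By \eqref{fhat},
\[
(f_n,R_0(n+z)f_n)=\frac{2b^2}{n^2}\int|a_n(k)|^2\int_{k^2}^\infty\frac{\mathfrak b(s^2\tau)}{\tau-n-z}\,d\tau\,dk .
\]
The inner integral equals
\[
-\mathfrak b(s^2k^2)\log(k^2-n-z)-s^2\int_{k^2}^\infty\mathfrak b'(s^2\tau)\log(\tau-n-z)\,d\tau .
\]
The function $|\log(\sigma-z)-\log(\sigma-i0)|$ is $\lesssim|z|/|\sigma|$ for $|\sigma|\ge2|z|$, and its integral over $|\sigma|\le2|z|$ is $O(|z|)$. Since $|z|\lesssim\ell^{-2}$, \eqref{an} shows that replacing $z$ by $i0$ costs $\lap\ell^{-2}\mathcal N^2$.

The real part of the value at $z=i0$ defines $(\phi,\Sigma_n\phi)$. The imaginary part vanishes for $n<0$. For $n\ge1$ it is $\frac12\mathfrak b(s^2n)(\phi,\Gamma_n\phi)$, and $\mathfrak b(s^2n)=1+O(\ell/\alpha)$. \qed

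\subsection{Proof of Lemma~\ref{Lesc}}\label{Sesc}
We treat the upper sign, and by density we may assume $u(t')\in H^2$. Let
\[
y=5\alpha+\kappa(t-t'),\qquad \Omega=1-\Theta_y,\qquad \tilde u=Z_+u .
\]
Then $\partial_1\Omega=\kappa\theta_y^2$ and $\partial_t\Omega=-\kappa^2\theta_y^2$, so
\[
\frac d{dt}(\tilde u,\Omega\tilde u)\ge2\kappa\Re(\theta_y^2\tilde u,p_1\tilde u)-\kappa^2\|\theta_y\tilde u\|^2-2b\,\big\|\Omega[Z_+,r^{-1}]\big\| .
\]
By \eqref{pos}, the sum of the first two terms is nonnegative.

The convolution kernel of $Z_+$ is bounded by $C_k(1+\kappa|x|)^{-k}$ for every $k$. Split $r^{-1}$ into a part supported in $r\le y/4$ and a part with Lipschitz constant $O(y^{-2})$. The first part lives in $|x_1|\le y/4$ and has $L^2$ norm $O(y^{1/2})$. A Hilbert--Schmidt bound shows that its contribution is smaller than any power of $1/y$. The second part contributes $O(\kappa^{-4}y^{-2})$.

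Integrating in $t$, we see that $(\tilde u,\Omega\tilde u)$ decreases by at most $C\kappa^{-5}/\alpha=o(1)$. Finally, $\Omega\le\one_{x_1\ge4\alpha}+o(1)$ for all $t\ge t'$, and $\Omega\ge\one_{x_1\ge6\alpha}-o(1)$ at $t=t'$. \qed

\section{Appendix}

\subsection{Regularity of the propagator}\label{Areg}
The function $\tilde u(t,x)=u(t,x+q\ee)$ evolves under $\tilde H(t)=H_C-\dot qp_3$. This operator has the fixed domain $H^2$, so the propagator exists and preserves $H^2$ \cite[Theorem X.70]{RS}. Let $\|u\|=1$.

The expectation of $(p-\dot q\ee/2)^2-b/|x|$ in $\tilde u$ has time derivative $-\ddot q\,(\tilde u,(p_3-\dot q/2)\tilde u)$. Since $|\dot q|,|\ddot q|\le\alpha$, this gives
\begin{equation}\label{kin}
\|\nabla u(t)\|\lesssim\|\nabla u(t')\|+\alpha\qquad\text{if } |t-t'|\le2\pi .
\end{equation}

Similarly, the rate of change of $\|\tilde H\tilde u\|$ is at most $\alpha\|p_3\tilde u\|\le C_\alpha(1+\|\tilde H\tilde u\|)^{1/2}$. So the $H^2$ norm grows at most quadratically in time. For $\eta>0$, the operator $(K-z)^{-1}=i\int_0^\infty e^{i\sigma(z-K)}d\sigma$ therefore preserves $L^2(\TT;H^2)$. By the equation, it maps this space into $\mathcal D$.

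\subsection{Proof of Lemma~\ref{Lspec}}\label{Aspec}
In the variable $y=(x-x_+)/\ell$, the operator $\ell^2H_\alpha$ becomes $-\Delta-W_\alpha$, where
\[
W_\alpha(y)=\frac1\pi\int_0^{2\alpha/\ell}\frac{d\sigma}{\sqrt{\sigma(2-\sigma\ell/\alpha)}\,|y+\sigma\ee|}.
\]
Measure $d$ and $\rho$ in the new units. By \eqref{avg}, $W_\alpha\lesssim d^{-1/2}\log(2d/\rho)$. So the $L^5$ norms of $W_\alpha$ on unit balls are bounded, and tend to zero as $d\to\infty$, uniformly in $\alpha$. Also $W_\alpha\to W$ off the axis, and hence in $L^4_{\rm loc}$. The picture at $x_-$ is the mirror image.

Consider normalized eigenfunctions with eigenvalue below a fixed negative number. For every $\delta>0$ there is $d_0$, independent of $\alpha$, with $W_\alpha\one_{d>d_0}\le\delta(p^2+1)$. Agmon's weighted energy estimate then bounds the eigenfunctions in $L^2(e^{cd}dy)$, uniformly in $\alpha$. Local elliptic estimates in $W^{2,5}$ give uniform exponential decay in $C^{1,2/5}$. This proves \eqref{env}. The same argument applies to the eigenfunctions of $h$.

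Any sequence of such eigenfunctions, with $\alpha\to\infty$, therefore has a subsequence that converges in $C^1_{\rm loc}$ around each turning point, with no loss of $L^2$ norm. The pair of limits is an eigenfunction of the direct sum of $h$ and its mirror image, and scalar products pass to the limit. So there are at most $2\mathfrak m$ eigenvalues in the given interval, and they tend to $\Lambda$.

Conversely, cutting off the eigenfunctions of $h$ and placing them at either turning point gives $2\mathfrak m$ asymptotically orthonormal quasimodes. Hence there are exactly $2\mathfrak m$ eigenvalues, and the quasimodes approach $\cG$.

For $\Lambda=\Lambda_0$, any limit of unit vectors of $\cG$ consists of $c_+\varphi$ at $x_+$ and the mirror image of $c_-\varphi$ at $x_-$, with $|c_+|^2+|c_-|^2=1$. This gives the limit of $\ell^3\sum_\pm|\phi(x_\pm)|^2$. \qed

\end{document}
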